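\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}

\newcommand{\ca}{\curvearrowright}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\fB}{\mathfrak B}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator*{\Lim}{Lim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[$\rm II_1$ factors of acylindrically hyperbolic groups]{On the structural theory of $\rm II_1$ factors of\\ acylindrically hyperbolic groups}
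\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the normalizers of amenable subalgebras in crossed products by groups acting acylindrically on hyperbolic spaces, without assuming weak compactness, weak amenability or exactness. It follows that every free ergodic p.m.p.\ action of a finite product of acylindrically hyperbolic groups gives a $\rm II_1$ factor with a unique Cartan subalgebra. We also show that the factor of an i.c.c.\ acylindrically hyperbolic group is prime and has no Cartan subalgebra, and that groups hyperbolic relative to amenable subgroups have strongly solid von Neumann algebras. Combined with theorems of Kida and of Guirardel and Horbez, our results imply that all free ergodic p.m.p.\ actions of non-exceptional mapping class groups and of $\mathrm{Out}(\mathbb F_N)$, $N\geq3$, are virtually $W^*$-superrigid.
\end{abstract}

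\maketitle
\tableofcontents

\section*{Introduction}

A free ergodic probability measure preserving (p.m.p.) action $\G\ca Y$ gives rise to a $\rm II_1$ factor $L^\infty(Y)\rtimes\G$. By Singer's theorem \cite{Si}, the position of the Cartan subalgebra $L^\infty(Y)$ in this factor records exactly the orbit equivalence class of the action. When there is no other Cartan subalgebra up to unitary conjugacy, rigidity theorems in ergodic theory therefore become theorems about factors. The group $\G$ is called \emph{$\mathcal C$-rigid} if this is so for all of its free ergodic p.m.p.\ actions.

The first uniqueness theorem for Cartan subalgebras is due to Ozawa and Popa \cite{OP}, who introduced weakly compact embeddings for the purpose. Chifan and Sinclair \cite{CS} and Chifan, Sinclair and Udrea \cite{CSU} extended the method to negatively curved groups. The main theorem of \cite{CSU} concerns an \emph{exact} group with a proper array, or with a quasi-cocycle that is proper relative to a family of subgroups. It says that a \emph{weakly compact} subalgebra of $L^\infty(Y)\rtimes\G$ either has amenable normalizer or intertwines into the crossed product by one of these subgroups. Popa and Vaes \cite{PV1,PV2} removed weak compactness for weakly amenable bi-exact groups, and deduced that the non-amenable ones are $\mathcal C$-rigid. Ioana \cite{Io} and Vaes \cite{Va} used their theorem to treat amalgamated free products.

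These results on arbitrary actions depend on the weak amenability of $\G$ or of an auxiliary group. They do not reach general relatively hyperbolic groups, mapping class groups or $\mathrm{Out}(\mathbb F_N)$. Without weak amenability, Boutonnet, Ioana and Peterson \cite{BIP} ruled out weakly compact Cartan subalgebras in the algebras of properly proximal groups. More recently, Chifan, Toyosawa and Yang \cite{CTY} obtained relative solidity and primeness for groups hyperbolic relative to exact subgroups, and Ariza Mej\'ia, Chifan, Fern\'andez Quero and Ioana \cite{ACFI} proved amenable absorption for hyperbolically embedded subgroups.

Weak compactness cannot be dropped in the full generality of \cite{CSU}. Indeed, $\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z)$ is bi-exact \cite{Oz} and has an infinite abelian normal subgroup. The aim of this paper is to show that both weak compactness and exactness can be dropped when the negative curvature comes from an acylindrical action. All groups are countable, and all tracial von Neumann algebras have separable predual.

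\subsection*{Statement of results}
Our main result is the following trichotomy. Its hypothesis on the limit set is recalled in Definition \ref{def:amen}. By a theorem of Oyakawa \cite{Oy}, every acylindrically hyperbolic group has a non-elementary acylindrical action that satisfies it.

\begin{thm}\label{main}
Let $\G$ act acylindrically on a geodesic hyperbolic space $(X,d)$ with base point $o$, and assume that the action on the limit set is amenable. Let $\G\ca(B,\tau)$ be a trace preserving action and $M=B\rtimes\G$. Let $A\subseteq pMp$ be a von Neumann subalgebra that is amenable relative to $B$, and put $P=\cN_{pMp}(A)''$. Then at least one of the following holds:
\begin{enumerate}
\item $A\preceq_M B$;
\item there is a $P$-central state on $p\langle M,e_B\rangle p$ whose restriction to $P$ is normal;
\item $P$ is \emph{elliptic}: there are $R>0$ and a non-zero $B$-$P$-subbimodule $\cE\subseteq L^2(M)p$ such that $u_\g\cE\perp\cE$ whenever $d(o,\g o)\geq R$.
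\end{enumerate}
\end{thm}

When $B$ is amenable, (2) implies that $P$ has a non-zero amenable direct summand. Condition (3) is the analogue of having a bounded orbit in $X$. For non-elementary actions neither can hold with $P=M$, which leads to the main application.

\begin{cor}\label{cartan}
Let $\G$ be a finite product of acylindrically hyperbolic groups, let $\G\ca(B,\tau)$ be trace preserving, and let $A\subseteq M=B\rtimes\G$ be regular and amenable relative to $B$. Then $A\preceq_MB$. In particular, $\G$ is $\mathcal C$-rigid and $L\G$ has no Cartan subalgebra.
\end{cor}

The next corollary combines this with the orbit equivalence superrigidity theorems of Kida \cite{Ki} and of Guirardel and Horbez \cite{GH}. For earlier results on surface braid groups and related groups, see \cite{CK}.

\begin{cor}\label{superrigid}
Let $\G$ be $\mathrm{Out}(\mathbb F_N)$ with $N\geq3$, or the mapping class group of an orientable surface of genus $g$ with $b$ punctures, where $3g+b>4$. Let $\G\ca Y$ and $\Lambda\ca Y'$ be free ergodic p.m.p.\ actions, with $\Lambda$ arbitrary. If $L^\infty(Y)\rtimes\G\cong L^\infty(Y')\rtimes\Lambda$, then the two actions are virtually conjugate.
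\end{cor}

We also confirm the primeness conjecture of Chifan, Kida and Pant \cite[Conjecture 8.2]{CKP} for acylindrically hyperbolic groups.

\begin{cor}\label{prime}
Let $\G$ be acylindrically hyperbolic. Then $L^\infty(Y)\rtimes\G$ is prime for every free ergodic p.m.p.\ action. If $\G$ is i.c.c., then $L\G$ is prime.
\end{cor}

For relatively hyperbolic groups the elliptic alternative becomes an intertwining. This gives versions of the main theorem and the product theorem of \cite{CSU} with no hypothesis on the peripheral subgroups or on the embedding. For $\G=\G_1\times\dots\times\G_n$ we write $\hat\G_i=\prod_{k\neq i}\G_k$.

\begin{thm}\label{relhyp}
Let $\G=\G_1\times\dots\times\G_n$, where $n\geq1$ and each $\G_i$ is finitely generated and hyperbolic relative to a non-empty finite family $\mathcal G_i$ of subgroups. Let $M=B\rtimes\G$ be a tracial crossed product, let $A\subseteq pMp$ be amenable relative to $B$, and put $P=\cN_{pMp}(A)''$. Then $A\preceq_MB\rtimes(\hat\G_i\times\Sigma)$ for some $i$ and some $\Sigma\in\mathcal G_i$, or condition (2) of Theorem \ref{main} holds. If $B$ is amenable, the second alternative can be replaced by the amenability of $P$.
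\end{thm}

\begin{cor}\label{solid}
If a finitely generated group $\G$ is hyperbolic relative to a finite family of amenable subgroups, then $L\G$ is strongly solid: every diffuse amenable subalgebra has amenable normalizer.
\end{cor}

The proof is modeled on Adams's argument in ergodic theory \cite{Ad}, where an amenable subrelation selects at most two boundary points. As in Boutonnet and Carderi \cite{BC}, we replace invariant measures by central states. The key step, Theorem \ref{twoends}, shows that every $A$-central boundary state is within distance $3/2$ of one of two fixed states. Convexity in a Hilbert space then produces a state fixed by the normalizer. The idea that a representation should have at most two boundary realizations comes from the duplicity conjecture for free groups; see Hebisch, Kuhn and Steger \cite{HKS}. Our analytic input is a variant of Cotlar's argument, inspired by the free Hilbert transforms of Mei and Ricard \cite{MR}.

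Two limitations should be noted. We do not treat all groups with a quasi-cocycle, and in particular we do not settle $\mathcal C$-rigidity for all groups with positive first $\ell^2$-Betti number. Also, for non-amenable $B$, condition (2) asks for less than the relative amenability obtained in \cite{PV2}, since the state need only be normal on $P$ and not on $pMp$.

\section{Popa's Intertwining Techniques and Relative Amenability}

Let $(M,\tau)$ be a tracial von Neumann algebra with subalgebras $A\subseteq pMp$ and $Q\subseteq M$. We write $A\preceq_MQ$ when a corner of $A$ embeds into $Q$ inside $M$ in the sense of Popa. Let $J$ be the canonical conjugation on $L^2(M)$, so that $\langle M,e_Q\rangle=(JQJ)'$.

\begin{thm}[Popa {\cite[Section 2]{Po2}}]\label{popa}
The following are equivalent:
\begin{enumerate}
\item $A\preceq_MQ$;
\item $A'\cap p\langle M,e_Q\rangle p$ contains a non-zero positive element of finite trace;
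\item there is no sequence $y_n\in\cU(A)$ with $\|E_Q(xy_nx')\|_2\to0$ for all $x,x'\in M$.
\end{enumerate}
\end{thm}

The following known facts are needed only for the corollaries.

\begin{prop}\label{known}
\begin{enumerate}
\item \cite[Theorem A.1]{Po1} If $A,B$ are Cartan subalgebras of a $\rm II_1$ factor $M$ and $A\preceq_MB$, then they are unitarily conjugate.
\item \cite[Lemmas 2.4 and 2.8]{DHI} Let $A\subseteq M=B\rtimes(\G_1\times\dots\times\G_n)$ be regular. If $Az\preceq_MB\rtimes\hat\G_i$ for all $i$ and all non-zero projections $z\in\mathcal Z(M)$, then $A\preceq_MB$.
\item \cite[Lemma 9.4]{Io} Let $\Sigma<\G$ be almost malnormal, so that $L\Sigma\subseteq L\G$ is mixing. If $A\subseteq p(L\G)p$ is diffuse and $A\preceq L\Sigma$, then $\cN_{p(L\G)p}(A)''\preceq L\Sigma$.
\end{enumerate}
\end{prop}

Following \cite{OP}, $A$ is \emph{amenable relative to} $Q$ if there is an $A$-central state on $p\langle M,e_Q\rangle p$ that restricts to the normalized trace on $pMp$. An amenable $A$ has this property for every $Q$.

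\begin{rem}\label{summand}
Let $\varphi$ be a $P$-central state on $p\langle M,e_B\rangle p$ that is normal on $P$, and let $z\in\mathcal Z(P)$ be the support of the trace $\varphi|_P$. The formula $\varphi(E(T)x)=\varphi(Tx)$, $x\in Pz$, defines a conditional expectation $E:z\langle M,e_B\rangle z\to Pz$. If $B$ is amenable, then $\langle M,e_B\rangle$ is injective, and so $Pz$ is amenable.
\end{rem}

From now on $M=B\rtimes\G$, and $M_0$ is the linear span of the spaces $Bu_\g$. We write $x\in L^2(M)$ as $\sum_\g x_\g$ with $x_\g\in L^2(B)u_\g$, and say that $x$ is supported in $F\subseteq\G$ if $x_\g=0$ for $\g\notin F$. To avoid confusion with products, the image of $x$ under an operator $T$ on $L^2(M)$ is often written $T[x]$. The algebra $\ell^\infty(\G)$ acts on $L^2(M)$ by
\[
f[x]=\sum_\g f(\g)x_\g .
\]
It lies in $\langle M,e_B\rangle$ and commutes with $B$, and $u_\g fu_\g^*=\g f:=f(\g^{-1}\,\cdot\,)$. We put $T^{\op}=JT^*J$. Thus $f^{\op}[x]=\sum_\g f(\g^{-1})x_\g$, and $z^{\op}[x]=xz$ for $z\in M$.

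\begin{lem}\label{tail}
Let $(y_n)$ be a bounded sequence in $M$ with $\|E_B(xy_nx')\|_2\to0$ for all $x,x'\in M$. Let $H$ carry a representation of $B$, and let $K:L^2(M)\to H$ be bounded and left $B$-linear. If $\sum_{\g\in F}\|Ku_\g\|^2<\infty$, then $\|K(1_F[\eta y_n])\|\to0$ for every $\eta\in L^2(M)$.
\end{lem}

\begin{proof}
We may assume that $\eta\in M$ and $\|\eta y_n\|\leq1$. Write $\eta y_n=\sum_\g b_{n,\g}u_\g$. Then $\sum_\g b_{n,\g}b_{n,\g}^*\leq1$, so for $F'\subseteq F$ we have
\[
\|K(1_{F'}[\eta y_n])\|=\Big\|\sum_{\g\in F'}b_{n,\g}Ku_\g\Big\|\leq\Big(\sum_{\g\in F'}\|Ku_\g\|^2\Big)^{1/2}.
\]
This is small for a suitable cofinite $F'\subseteq F$. The finitely many remaining terms tend to $0$, because $\|b_{n,\g}\|_2\to0$.
\end{proof}

\section{Separated Sets and the Boundary of an Acylindrical Action}

In this section we isolate the geometry that will be used, and then give the examples.

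\subsection{Separated sets}
Let $X$ be a geodesic metric space whose Gromov products $(v|w)_z=\frac12(d(v,z)+d(w,z)-d(v,w))$ satisfy
\begin{equation}\label{hyp}
(v|w)_z\geq\min\{(v|v')_z,(v'|w)_z\}-\de .
\end{equation}
An isometric action $\G\ca X$ is \emph{acylindrical} if for every $c$ there are $L,N$ such that, whenever $d(s,t)\geq L$, at most $N$ elements of $\G$ move both $s$ and $t$ by at most $c$. We fix such an action, and fix $L>\de$ and $N$ corresponding to $c=54\de+1$. We write
\[
|\g|=d(o,\g o),\qquad(\g|\g')=(\g o|\g'o)_o,\qquad\Omega_n=\{\g:n\leq|\g|<n+1\}.
\]

Suppose that $d(v,z)+d(z,w)\leq d(v,w)+c$, and that the same holds for $z'$. Then $(z|w)_v\geq d(v,z)-c/2$, and likewise for $z'$. Hence \eqref{hyp} gives
\begin{equation}\label{line}
d(z,z')\leq|d(v,z)-d(v,z')|+c+2\de .
\end{equation}

\begin{defn}
A quadruple $(v,s,t,w)$ is \emph{$c$-aligned} if $d(v,s)+d(s,t)+d(t,w)\leq d(v,w)+c$.

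Two sets $E,F\subseteq\G$ are \emph{separated} if there are $s,t\in X$ with $d(s,t)\geq L$ such that $(\g'o,s,t,\g o)$ is $6\de$-aligned for all $\g'\in F$ and $\g\in E$. This condition is symmetric in $E$ and $F$.

A set $Z\subseteq\G$ is \emph{$E$-spread} if there is a constant $C$ such that:
\begin{enumerate}
\item $(\ka^{-1}|\g)\leq C$, or equivalently $(\ka|\ka\g)\geq|\ka|-C$, for all $\ka\in Z$ and $\g\in E$;
\item for each $n$, every element of $\G$ lies in at most $C$ of the sets $\ka E$, $\ka\in Z\cap\Omega_n$.
\end{enumerate}
\end{defn}

\begin{lem}\label{geometry}
\begin{enumerate}
\item Let $g\in\G$ and $r\geq0$, with $r+L\leq|g|$. If $E\subseteq\{\g:(\g|g)\geq r+L\}$ and $F\subseteq\{\g:(\g|g)\leq r\}$, then $E$ and $F$ are separated.
\item If $E$ and $F$ are separated, then $F^{-1}$ is $E$-spread.
\item If $E$ and $F$ are separated, there is an $E$-spread set $Z$ such that $Z^{-1}$ is $F$-spread and $EE^{-1}\cap FF^{-1}\subseteq Z\cup Z^{-1}$.
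\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $s,t\in[o,go]$ at distances $r$ and $r+L$ from $o$. Let $\g\in E$ and $\g'\in F$. By \eqref{hyp} we have $(\g o|t)_o\geq r+L-\de$ and $(\g'o|s)_o\geq(\g'|g)-\de$. Since $L>\de$, \eqref{hyp} also gives $(\g'|g)\geq(\g'|\g)-\de$. Therefore
\[
d(t,\g o)\leq|\g|-r-L+2\de,\qquad d(\g'o,s)\leq|\g'|+r-2(\g'|\g)+4\de .
\]
Adding these and $d(s,t)=L$ gives the required alignment.

For (2) and (3), let $s,t$ separate $E$ and $F$. We first show that $Z$ is $E$-spread provided there is $v\in X$ such that
\begin{equation}\label{criterion}
(v,\ka s,\ka t,\ka\g o)\text{ is $26\de$-aligned for all }\ka\in Z,\ \g\in E.
\end{equation}
Indeed, we then have $(\ka^{-1}v|\g o)_s\leq13\de$, so $(\ka^{-1}|\g)\leq13\de+d(o,v)+d(o,s)$. Next, let $\ka,\ka'\in Z$ satisfy $\ka E\cap\ka'E\neq\emptyset$ and $|d(v,\ka s)-d(v,\ka's)|\leq1$. Alignment gives $|d(v,\ka t)-d(v,\ka't)|\leq26\de+1$. By \eqref{line}, both $d(\ka s,\ka's)$ and $d(\ka t,\ka't)$ are at most $54\de+1$. So a given element lies in at most $N$ of the sets $\ka E$ with $d(v,\ka s)$ in a given unit interval. Since $d(v,\ka s)-|\ka|$ is bounded, $Z$ is $E$-spread.

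(2) Condition \eqref{criterion} holds for $Z=F^{-1}$ and $v=o$.

(3) If $\ka\in EE^{-1}\cap FF^{-1}$, there are $v\in(F\cap\ka F)o$ and $w\in(E\cap\ka E)o$. Let $Z$ be the set of those $\ka$ for which $v$ can be chosen with $d(v,\ka s)\geq d(v,s)$. If the opposite inequality holds, then $\ka^{-1}\in Z$, as witnessed by $\ka^{-1}v$.

Let $\ka\in Z$. Both $(v,s,t,w)$ and $(v,\ka s,\ka t,w)$ are $6\de$-aligned, and consequently $d(w,t)\geq d(w,\ka t)-6\de$. By \eqref{line},
\[
d(v,s)+d(s,\ka s)\leq d(v,\ka s)+8\de,\qquad d(w,\ka t)+d(\ka t,t)\leq d(w,t)+20\de .
\]
For $\g\in E$ the quadruple $(v,\ka s,\ka t,\ka\g o)$ is $6\de$-aligned. By the first inequality, $(s,\ka s,\ka t,\ka\g o)$ is $14\de$-aligned. Thus $Z$ is $E$-spread.

For $\g'\in F$ the quadruple $(w,t,s,\g'o)$ is $6\de$-aligned. By the second inequality, $(\ka t,t,s,\g'o)$ is $26\de$-aligned. Translating by $\ka^{-1}$ gives \eqref{criterion} for $Z^{-1}$, with $F,t,s$ in place of $E,s,t$ and with $v=t$.
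\end{proof}

\subsection{The boundary}
Let $\partial\G\subseteq\partial X$ be the limit set of the orbit $\G o$. For small $\e>0$, the chain construction \cite[III.H.3.21]{BH} gives a symmetric function $\varrho$ on $\G\times\G$ that satisfies the triangle inequality and
\[
\tfrac12e^{-\e(\g|\g')}\leq\varrho(\g,\g')\leq e^{-\e(\g|\g')} .
\]
Let $\cL\subseteq\ell^\infty(\G)$ consist of the functions $f$ for which $|f(\g)-f(\g')|\leq C_fe^{-\e(\g|\g')}$ for some constant $C_f$. This is a unital $*$-algebra, invariant under left translations and, for real functions, under Lipschitz functional calculus. It contains every $\varrho(\cdot,g)$. Let $\cC$ be its norm closure.

Functions in $\cC$ extend continuously to $\partial\G$. This identifies $\partial\G$ with an invariant $G_\de$ subset of the spectrum of $\cC$, namely the set where $\inf_g\varrho(\cdot,g)=0$. Its preimage in $\beta\G$ is the set of ultrafilters along which the orbit converges to a point of $\partial X$. The complement of this preimage is the union of the closed sets
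\[
Y_r=\{\mathcal V\in\beta\G:\ \lim_{\g\to\mathcal V}(\g|g)\leq r\text{ for all }g\in\G\},\qquad r\in\mathbb N.
\]

\begin{lem}\label{partition}
Let $\nu$ be a finite Borel measure on $\partial\G$ and let $r,\alpha>0$. There are non-negative $\theta_1,\dots,\theta_m\in\cL$ such that $\sum_i\theta_i\leq1$, $\int(1-\sum_i\theta_i)^2d\nu<\alpha^2$, and $(\g|\g')\geq r$ whenever $\g,\g'$ lie in the support of the same $\theta_i$.
\end{lem}

\begin{proof}
Enumerate $\G=\{g_1,g_2,\dots\}$ and put $t=e^{-\e r}/8$. Choose $0\leq h_i\leq1$ in $\cL$, equal to $1$ where $\varrho(\cdot,g_i)\leq t$ and to $0$ where $\varrho(\cdot,g_i)\geq2t$. The sets $\{h_i=1\}$ cover $\partial\G$. Take $\theta_i=h_i\prod_{k<i}(1-h_k)$ and $m$ large.
\end{proof}

\begin{defn}\label{def:amen}
The action on the limit set is \emph{amenable} if it is amenable in Zimmer's sense for every quasi-invariant probability measure $\nu$ on $\partial\G$. This means that there are Borel maps $m_k:\partial\G\to\mathrm{Prob}(\G)$ with $\int\|m_k(\g\lambda)-\g m_k(\lambda)\|_1\,d\nu(\lambda)\to0$ for all $\g\in\G$.
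\end{defn}

\begin{examples}\label{examples}
{\bf A. Acylindrically hyperbolic groups.} These are the groups with a non-elementary acylindrical action on a hyperbolic space \cite{Os}. They are non-amenable, and they include the groups of Corollary \ref{superrigid}. By \cite[Theorem 1.1 and Corollary 1.2]{Oy}, each of them has an unbounded hyperbolic Cayley graph on which it acts acylindrically, with amenable action on the boundary.

\smallskip\noindent{\bf B. Relatively hyperbolic groups.} Let $\G$ be finitely generated and hyperbolic relative to a finite family $\mathcal G$, and let $X$ be the coned-off Cayley graph. Vertex stabilizers are trivial or conjugate to members of $\mathcal G$. The action is acylindrical \cite[Proposition 5.2]{Os}, so stabilizers of points of $\partial X$ are virtually cyclic \cite[Theorem 1.1]{Os}. The orbit relation on $\partial X$ is hyperfinite \cite{Ka}. Hence the action on $\partial X$ is amenable \cite[Theorem 5.1]{AEG}.

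Bowditch \cite[Section 8]{Bo} gives the union $\Delta X$ of the vertex set and $\partial X$ a $\G$-invariant compact Hausdorff topology. Vertices that converge in $\Delta X$ to a point of $\partial X$ also converge to it in Gromov's sense.
\end{examples}

\section{Boundary Modules and a Cotlar Type Inequality}

Let $\cA_0\subseteq\langle M,e_B\rangle$ be the $*$-algebra generated by $M_0$ and $\cL$, and let $\cA$ be its norm closure. The algebra $\cA_0$ is spanned by the products $fx$, and also by the products $xf$, with $f\in\cL$ and $x\in M_0$.

A \emph{module} is a Hilbert space with a unital representation of $\cA$; for example, $L^2(M)$ is a module. A vector $\zeta$ in a module is \emph{tame} if $\|x\zeta\|\leq\|x\|_2$ for all $x\in M_0$. Every contraction of $M$ is a tame vector of $L^2(M)$. A vector is \emph{conical} if its spectral measure for $\cC$ is concentrated on $\partial\G$. The conical vectors form a closed submodule.

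We do not assume that $M_0$ acts normally on a module. As in \cite{DKP}, this is handled in the bidual. The weak closure of $M_0$ in $\cA^{**}$ has a central summand isomorphic to $M$. So there is a normal $*$-homomorphism
\[
j:M\to\cA^{**},\qquad j(x)=xj(1)\quad(x\in M_0).
\]
Tame vectors are fixed by $j(1)$. By Kaplansky's theorem there is a net of contractions $x_k\in M_0$ such that
\begin{equation}\label{normalpart}
x_k\to j(1)\text{ strongly in }\cA^{**},\qquad\text{and hence}\qquad\|x_k-1\|_2\to0 .
\end{equation}

A bounded sequence $(a_n)$ in $L^2(M)$ \emph{escapes} if $\|1_{\Omega_m}[a_n]\|_2\to0$ for every $m$. Since $(\g|\g\ka)\geq|\g|-|\ka|$, an escaping sequence satisfies
\begin{equation}\label{small}
\|f[a_nx]-f[a_n]x\|_2\to0\qquad(f\in\cL,\ x\in M_0).
\end{equation}

\begin{lem}\label{commute}
Let $f,\varphi\in\cL$, with $\varphi$ supported in $E$, and let $Z$ be $E$-spread. There is $C$ such that, for every tame vector $\zeta$ in any module and every $x\in M_0$ supported in $Z$,
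\begin{enumerate}
\item $\big\|\sum_\ka(f-f(\ka))\,x_\ka\varphi\zeta\big\|\leq C\sum_ne^{-\e n}\|1_{\Omega_n}[x]\|_2$;
\item $|\ip{x\varphi\zeta}{\varphi\zeta}|\leq C\|x\|_2$.
\end{enumerate}
Moreover, (2) holds for all $x\in M_0$ supported in $Z\cup Z^{-1}$.
\end{lem}

\begin{proof}
(1) The term indexed by $\ka$ equals $h_\ka x_\ka\zeta$, where $h_\ka=(f-f(\ka))\cdot(\ka\varphi)$. This function is supported in $\ka E$. The first condition on $Z$ gives $\|h_\ka\|_\infty\leq C_1e^{-\e|\ka|}$. The second then gives $\sum_{\ka\in Z\cap\Omega_n}|h_\ka|^2\leq C_2^2e^{-2\e n}$. Hence
\[
\Big\|\sum_{\ka\in Z\cap\Omega_n}h_\ka x_\ka\zeta\Big\|\leq C_2e^{-\e n}\Big(\sum_{\ka\in\Omega_n}\|x_\ka\zeta\|^2\Big)^{1/2}\leq C_2e^{-\e n}\|1_{\Omega_n}[x]\|_2 .
\]
Now sum over $n$.

(2) We have
\[
\ip{x\varphi\zeta}{\varphi\zeta}=\ip{\varphi\zeta}{\bar\varphi[x]^*\zeta}+\Big\langle\sum_\ka(\bar\varphi-\bar\varphi(\ka))x_\ka\varphi\zeta,\ \zeta\Big\rangle .
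\]
The first term is $O(\|x\|_2)$ by tameness, and the second by (1). For the last assertion, write $x=x'+x''^*$ with $x',x''$ supported in $Z$ and $\|x'\|_2,\|x''\|_2\leq\|x\|_2$.
\end{proof}

In general neither $\psi[a]$ nor $\varphi\zeta$ below is bounded in the operator sense. Separation of the supports nevertheless controls their product.

\begin{prop}\label{cotlar}
Let $\varphi,\psi\in\cL$ have separated supports. There is $C$ such that
\[
\|\psi[a]^*\varphi\zeta\|\leq C
\]
for every contraction $a\in M_0$ and every tame vector $\zeta$ in any module.
\end{prop}

\begin{proof}
Let $E$ and $F$ be the supports of $\varphi$ and $\psi$, and take $Z$ as in Lemma \ref{geometry}(3). Put $z=\psi[a]\in M_0$, so that $zz^*$ is supported in $FF^{-1}$. Let $x$ be the restriction of $zz^*$ to $EE^{-1}\cap FF^{-1}$. Both $x$ and $x^*$ are supported in $Z\cup Z^{-1}$.

We have $Bu_\ka\varphi\zeta\perp\varphi\zeta$ for $\ka\notin EE^{-1}$. Hence Lemma \ref{commute} gives
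\[
\|z^*\varphi\zeta\|^2=\ip{x\varphi\zeta}{\varphi\zeta}\leq C_1\|x\|_2 .
\]
Apply the same lemma to the tame vector $a\in L^2(M)$, the function $\psi$ and the $F$-spread set $Z^{-1}$. It gives
\[
\|x\|_2^2=\tau(x^*zz^*)=\ip{x^*\psi[a]}{\psi[a]}\leq C_2\|x\|_2 .
\]
Therefore $\|z^*\varphi\zeta\|^2\leq C_1C_2$.
\end{proof}

\section{Central States and Elliptic Subalgebras}\label{sec:central}

In this section and the next, $A\subseteq pMp$ satisfies $A\npreceq_MB$, and $P=\cN_{pMp}(A)''$. We rescale the trace so that $\tau(p)=1$. By Theorem \ref{popa} we can fix $y_n\in\cU(A)$ with $\|E_B(xy_nx')\|_2\to0$ for all $x,x'\in M$. Ellipticity of a subalgebra is defined as in Theorem \ref{main}(3).

A \emph{central state} is a state $\om$ on $\langle M,e_B\rangle$ such that $\om(x)=\tau(pxp)$ for $x\in M$, and $\om(a^*Ta)=\om(T)$ for $a\in\cU(A)$. Central states exist exactly when $A$ is amenable relative to $B$.

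Let $(H,\xi)$ be the GNS representation of a central state. Put
\[
V:L^2(M)\to H,\qquad Vx=x\xi .
\]
This is a left $M$-linear partial isometry with initial space $L^2(M)p$. For $a\in\cU(A)$, the formula $(T\xi)\cdot a=Ta\xi$ defines a unitary on $H$ that commutes with $\langle M,e_B\rangle$, and $V(xa)=(Vx)\cdot a$. We call $\om$ \emph{conical} if $\xi$ is conical. Equivalently, the spectral measure of $\xi$ on $\beta\G$ vanishes on every $Y_r$.

For $g\in\G$ put $U_g=\{\g:(\g|g)\geq|g|/2\}$. Since $(g^{-1}\g|g^{-1})=|g|-(\g|g)$, we have $g^{-1}(\G\setminus U_g)\subseteq U_{g^{-1}}$.

\begin{lem}\label{local}
Let $K$ be a non-zero positive operator on $L^2(M)p$ that commutes with the left action of $B$ and the right action of $A$. Suppose there is $R$ such that
\[
\sum_{\g\in U_g}\|K(u_\g x)\|_2^2<\infty\qquad\text{for all }x\in Mp\text{ and }|g|\geq R.
\]
Then $P$ is elliptic.
\end{lem}

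\begin{proof}
Let $|g|\geq R$ and $u\in\cN_{pMp}(A)$. Consider vectors $\eta=(K\eta_0)u$ and $\eta'=u_gK\eta_0'$. Then $\eta y_n=K(\eta_0uy_nu^*)u$ and $\eta'y_n=u_gK(\eta_0'y_n)$. With $F=g^{-1}(\G\setminus U_g)$ we obtain
\begin{align*}
|\ip{\eta}{\eta'}|&=\big|\ip{\eta y_n}{1_{U_g}[\eta'y_n]}+\ip{1_{\G\setminus U_g}[\eta y_n]}{\eta'y_n}\big|\\
&\leq\|\eta_0\|_2\,\big\|K\big(1_{U_g}[\eta'y_n]\,u^*\big)\big\|_2+\|\eta_0'\|_2\,\big\|K\big(1_F[u_g^*\eta y_n]\,p\big)\big\|_2 .
\end{align*}
Both terms tend to $0$ by Lemma \ref{tail}, applied to $\zeta\mapsto K(\zeta u^*)$ and to $\zeta\mapsto K(\zeta p)$. Thus $\eta\perp\eta'$. The closed span $\cE$ of $(\operatorname{ran}K)\,\cN_{pMp}(A)$ is therefore a $B$-$P$-bimodule with $u_g\cE\perp\cE$ for all $|g|\geq R$.
\end{proof}

\begin{prop}\label{elliptic}
The algebra $P$ is elliptic in each of the following cases:
\begin{enumerate}
\item there is a central state that is not conical;
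\item $A$ is elliptic.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Choose $r$ with $1_{Y_r}\xi\neq0$, and put $K=V^*1_{Y_r}V$. Then $\|K(u_\g x)\|_2\leq\|1_{\g^{-1}Y_r}x\xi\|$. By Lemma \ref{local} it suffices to show, for $|g|\geq2(r+1+L)$, that the sets $\g^{-1}Y_r$ with $\g\in U_g$ have bounded overlap.

Fix $\mathcal V\in\beta\G$. Suppose that $\g_1\mathcal V,\g_2\mathcal V\in Y_r$, and put $v_i=\g_i^{-1}o$. Then
\[
d(v_1,v_2)=\lim_{\g\to\mathcal V}\big((\g o|v_2)_{v_1}+(\g o|v_1)_{v_2}\big)\leq2r .
\]
So the elements $\g$ with $\g\mathcal V\in Y_r$ lie in at most $2r+2$ of the sets $\Omega_n$.

Every ultrafilter in $Y_r$ contains $F=\{\g:(\g|g)\leq r+1\}$. Thus $\g\mathcal V\in Y_r$ implies $\g^{-1}F\in\mathcal V$. By Lemma \ref{geometry}, the set $U_g^{-1}$ is $F$-spread. Hence each $\Omega_n$ contains a bounded number of $\g\in U_g$ with $\g\mathcal V\in Y_r$, as required.

(2) Let $\cE$ and $R$ witness the ellipticity of $A$, and let $K$ be the projection onto $\cE$. Put $F=\{h:|h|\leq R\}$, and let $|g|\geq2(R+L)$. The projections $u_\g^*Ku_\g$ and $u_{\g'}^*Ku_{\g'}$ are orthogonal unless $\g'\in F\g$. By Lemma \ref{geometry}, the set $F=F^{-1}$ is $U_g$-spread, and it meets only finitely many $\Omega_n$. So there is $C$ with $|F\g\cap U_g|\leq C$ for all $\g$. The projections $u_\g^*Ku_\g$, $\g\in U_g$, therefore split into finitely many orthogonal families, and Lemma \ref{local} applies.
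\end{proof}

\begin{lem}\label{escape}
If there is a conical central state, then $(y_n)$ escapes.
\end{lem}

\begin{proof}
Fix $R,\alpha>0$ and put $F=\{\g:|\g|\leq R\}$. Apply Lemma \ref{partition} to the spectral measure of $\xi$, with $r=R+L$. The vector $y_n\xi=\xi\cdot y_n$ has the same spectral measure as $\xi$, so
\[
\|1_F[y_n]\|_2^2=\ip{V1_F[y_n]}{y_n\xi}\leq\alpha+\sum_i\|\theta_iV1_F[y_n]\| .
\]
By Lemma \ref{geometry}, the support of $\theta_i$ is separated from $F$. It follows that $\sum_{\g\in F}(\g^{-1}\theta_i)^2$ is bounded, and so $\sum_{\g\in F}\|\theta_iVu_\g\|^2<\infty$. By Lemma \ref{tail}, each term of the finite sum above tends to $0$.
\end{proof}

\section{The Two Ends of an Amenable Subalgebra}

Fix a free ultrafilter on $\mathbb N$, and write $\Lim$ for the limit along it. The sequence $(y_n)$ defines two states on $\cA$:
\[
\om_+(T)=\Lim_n\ip{T[y_n]}{y_n},\qquad\om_-(T)=\Lim_n\ip{T[y_n^*]}{y_n^*}.
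\]
They play the roles of the attracting and repelling points of a sequence of isometries. They do not depend on the choice of a central state.

\begin{thm}\label{twoends}
Let $\om$ be a conical central state, restricted to $\cA$. For every $T\in\cA_0$,
\begin{equation}\label{key}
\|\om-\om_+\|\leq2\,\om(T^*T)^{1/2}+2\,\om_-\big((1-T)(1-T)^*\big)^{1/2}.
\end{equation}
Consequently, $\min\{\|\om-\om_+\|,\|\om-\om_-\|\}\leq3/2$.
\end{thm}

\begin{proof}
Let $H,\xi,V$ be as in Section \ref{sec:central}. Choose contractions $a_n\in M_0$ with $\|a_n-y_n\|_2\to0$. By Lemma \ref{escape}, $(a_n)$ escapes.

The space $j(1)H$ is a normal $M$-module containing $VL^2(M)$, and every normal $M$-module embeds in a multiple of $L^2(M)$. So there are a set $I\ni0$ and an $M_0$-linear partial isometry
\[
W:\mathcal H=L^2(M)\otimes\ell^2(I)\to H,\qquad WW^*=j(1),\quad W(x\otimes\de_0)=Vx .
\]
We let $\cA$ act on the first tensor factor of $\mathcal H$. Fix $T\in\cA_0$, and define a bounded sequence in $\mathcal H$ by
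\[
w_n=a_nW^*T\xi-T^{\op}[a_n]\otimes\de_0 .
\]
We will show that
\begin{equation}\label{claim}
\Lim_n\ip{(SW-WS)w_n}{y_n\xi}=0\qquad\text{for all }S\in\cA_0 .
\end{equation}

Fix a contraction $x\in M_0$ and put $\zeta_n=x^*y_n\xi=(x^*\xi)\cdot y_n$. These vectors are tame and conical, and their spectral measure does not depend on $n$.

\smallskip\noindent\emph{Step 1. If $\varphi,\psi\in\cL$ have separated supports, then}
\begin{equation}\label{step1}
\Lim_n\ip{W\psi w_n}{\varphi\zeta_n}=0 .
\end{equation}

By Proposition \ref{cotlar}, the formula $\Phi(\eta)=\Lim_n\ip{\psi[a_n]\eta}{\varphi\zeta_n}$ defines a bounded functional on $H$. We compute $\Phi(j(1)T\xi)$ in two ways.

First, we have
\begin{equation}\label{first}
\Phi(W\beta)=\Lim_n\ip{W\psi(a_n\beta)}{\varphi\zeta_n}\qquad(\beta\in\mathcal H).
\end{equation}
For $\beta=z\otimes\de_i$ with $z\in M_0$, this follows from \eqref{small} and the $M_0$-linearity of $W$. Both sides are continuous in $\beta$, so it holds in general.

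Second, we claim that
\begin{equation}\label{second}
\Phi(T'\xi)=\Lim_n\ip{V\psi T'^{\op}[a_n]}{\varphi\zeta_n}\qquad(T'\in\cA_0).
\end{equation}
It suffices to take $T'=fz$ with $f\in\cL$ and $z\in M_0$. Put $z_n=\psi[a_n]^*$. Then
\[
\big\langle\big(\psi[a_n]f-(\psi f^{\op})[a_n]\big)z\xi,\ \varphi\zeta_n\big\rangle=\Big\langle z\xi,\ \sum_\ka(\bar f-\bar f(\ka))(z_n)_\ka\varphi\zeta_n\Big\rangle .
\]
The sequence $(z_n)$ escapes. By Lemma \ref{geometry}(2), it is supported in a fixed set that is spread with respect to the support of $\varphi$. So the right side tends to $0$ by Lemma \ref{commute}(1). Moreover, $T'^{\op}[a_n]=f^{\op}[a_n]z$, and by \eqref{small}
\[
\big\|(\psi f^{\op})[a_n]\,z-\psi\big[f^{\op}[a_n]z\big]\big\|_2\to0 .
\]
This proves \eqref{second}.

Now apply \eqref{second} to $T'=x_kT$, with $x_k$ as in \eqref{normalpart}. We have $(x_kT)^{\op}[a_n]=T^{\op}[a_nx_k]$ and $\|a_nx_k-a_n\|_2\leq\|x_k-1\|_2$ for all $n$. Taking the limit in $k$ gives
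\[
\Phi(j(1)T\xi)=\Lim_n\ip{V\psi T^{\op}[a_n]}{\varphi\zeta_n}.
\]
Subtracting this from \eqref{first}, with $\beta=W^*T\xi$, gives \eqref{step1}.

\smallskip\noindent\emph{Step 2. Equation \eqref{step1} holds whenever there is $r$ such that $(\g|\g')\leq r$ for all $\g\in\operatorname{supp}\varphi$ and $\g'\in\operatorname{supp}\psi$.}

Given $\alpha>0$, apply Lemma \ref{partition} to the common spectral measure of the $\zeta_n$, with $r+L$ in place of $r$. If $\theta_i\varphi\neq0$, choose $g$ in its support. Lemma \ref{geometry}(1) then shows that $\theta_i\varphi$ and $\psi$ have separated supports. So Step 1 applies to each pair $(\theta_i\varphi,\psi)$. The remainder is $O(\alpha)$, because $\|(1-\sum_i\theta_i)\zeta_n\|<\alpha$ for all $n$.

\smallskip\noindent\emph{Step 3. For every $f\in\cL$ we have $\Lim_n\ip{(fW-Wf)w_n}{\zeta_n}=0$.}

We may assume that $f$ is real. Let $\alpha>0$, and let $(\chi_k)_{k\in\mathbb Z}$ be a Lipschitz partition of unity on $\mathbb R$ with $\chi_k$ supported in $[(k-1)\alpha,(k+1)\alpha]$. Put $f_k=\chi_k\circ f\in\cL$. Only finitely many of these are non-zero, and
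\[
\ip{(fW-Wf)w_n}{\zeta_n}=\sum_{k,l}\Big(\ip{Wf_lw_n}{(f-k\alpha)f_k\zeta_n}-\ip{W(f-k\alpha)f_lw_n}{f_k\zeta_n}\Big).
\]
If $|k-l|\geq3$, the values of $f$ on the supports of $f_k$ and $f_l$ differ by at least $\alpha$. Since $f\in\cL$, Gromov products between the two supports are bounded. These terms therefore have limit $0$ by Step 2.

If $|k-l|\leq2$, the term is at most $4\alpha\|f_lw_n\|\|f_k\zeta_n\|$ in modulus. As $\sum_kf_k^2\leq1$, these terms contribute at most $20\alpha\|w_n\|\|\zeta_n\|$ in total. Let $\alpha\to0$.

\smallskip
Since $W$ commutes with $x$, Step 3 is \eqref{claim} for $S=xf$. Thus \eqref{claim} holds on $\cA_0$.

To deduce \eqref{key}, note that centrality gives $\om(S)=\ip{Sy_n\xi}{y_n\xi}$. Also $\ip{VS[a_n]}{Vy_n}=\ip{S[a_n]}{y_n}$, because $y_n=y_np$. Hence
\[
\om(S)-\om_+(S)=\Lim_n\ip{(SW-WS)(a_n\otimes\de_0)}{y_n\xi}.
\]
Now write
\[
a_n\otimes\de_0=-w_n+a_nW^*T\xi+(1-T)^{\op}[a_n]\otimes\de_0 .
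\]
The first summand contributes nothing, by \eqref{claim}. The second has norm at most $\om(T^*T)^{1/2}$. The third has norm $\|(1-T^*)[a_n^*]\|_2$, whose limit is $\om_-((1-T)(1-T)^*)^{1/2}$. Since $\|SW-WS\|\leq2\|S\|$, we obtain \eqref{key}.

By Kaplansky's theorem, \eqref{key} extends to all $T\in\cA^{**}$. Let $T$ be the support projection of the positive part of $\om_--\om$. Then
\[
\om(T)+\om_-(1-T)=1-\tfrac12\|\om-\om_-\|.
\]
If $\|\om-\om_-\|>3/2$, this sum is less than $1/4$, and \eqref{key} gives $\|\om-\om_+\|\leq\sqrt2<3/2$.
\end{proof}

We can now pass from $A$ to its normalizer.

\begin{prop}\label{fixed}
Suppose that there is a conical central state. Then there are
\begin{itemize}
\item a non-zero projection $z\in P'\cap pMp$,
\item a module $H_1$, generated by one conical vector, with a commuting unital right action of $P$, and
\item an $M_0$-$P$-bimodular isometry $V_1:L^2(M)z\to H_1$,
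\end{itemize}
such that $\cC\,V_1L^2(M)z$ spans a dense subspace of $H_1$.
\end{prop}

\begin{proof}
Let $\om$ be a conical central state. For $u\in\cN_{pMp}(A)$, the state $\om_u=\om(u^*\,\cdot\,u)$ is again central. It is conical, because $u\xi$ lies in the closure of $M_0\xi$.

Regard these states, and $\om_\pm$, as normal states of $\cA^{**}$. Consider their representing vectors in the positive cone of the standard form $L^2(\cA^{**})$ \cite{Ha}. Since $u\xi=j(u)\xi$, we have $\om_u^{1/2}=j(u)\om^{1/2}j(u)^*$. Vectors in the cone have non-negative inner products, and the Powers--St{\o}rmer inequality says that $\|\varphi^{1/2}-\varphi'^{1/2}\|^2\leq\|\varphi-\varphi'\|$. Theorem \ref{twoends} therefore gives
\[
\ip{\om_u^{1/2}}{\om_+^{1/2}+\om_-^{1/2}}\geq\tfrac14\qquad\text{for all }u\in\cN_{pMp}(A).
\]

Let $\eta$ be the element of least norm in the closed convex hull of the vectors $\om_u^{1/2}$. By the last inequality, $\eta\neq0$. The normalizer acts unitarily on $j(p)L^2(\cA^{**})j(p)$ and preserves the hull, so it fixes $\eta$. Hence $j(a)\eta=\eta j(a)$ for all $a\in P$. The vector $\eta$ is tame and conical, since these conditions are closed and convex.

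Let $H_1$ be the closure of $\cA\eta$, with $P$ acting on the right through $j$. The map $x\mapsto j(x)\eta$ extends to a non-zero bounded $M_0$-$P$-bimodular map $V_0:L^2(M)p\to H_1$. Thus $V_0^*V_0$ is right multiplication by a positive element of $P'\cap pMp$. Let $z$ be the support of that element, and let $V_1$ be the polar part of $V_0$.
\end{proof}

Amenability of the action on the limit set is used only in the next step.

\begin{prop}\label{average}
Suppose that there is a conical central state, and that the action on the limit set is amenable. Let $z$ be as in Proposition \ref{fixed}, and let $B_0\subseteq B$ be a $\G$-invariant von Neumann subalgebra. Then there is a unital completely positive map
\[
\Psi:B_0'\cap\fB(L^2(M)p)\to(B_0\rtimes\G)'\cap\fB(L^2(M)z)
\]
that is bimodular for the right actions of $P$.
\end{prop}

\begin{proof}
For $f\in\cC$ the map $fV_1$ is $B$-$P$-bimodular, and the ranges of these maps span $H_1$. By polar decomposition, every non-zero $B$-$P$-subbimodule of $H_1$ contains a copy of a non-zero subbimodule of $L^2(M)p$. A maximality argument then gives a $B$-$P$-bimodular isometry $\iota:H_1\to L^2(M)p\otimes\ell^2(I)$ for some set $I$.

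Since $H_1$ is generated by a conical vector, the action of $\cC$ extends to a normal covariant representation of $D=L^\infty(\partial\G,\nu)$, for some quasi-invariant probability measure $\nu$. Averaging over the abelian group $\cU(D)$ with an invariant mean gives a conditional expectation $E_1:\fB(H_1)\to D'$.

Take $m_k$ as in Definition \ref{def:amen}, and let $m_k^\g\in D$ be the function $\lambda\mapsto m_k(\lambda)(\g)$. For $T\in D'$, define a weak limit by
\[
E_2(T)=\Lim_k\sum_{\g\in\G}m_k^\g\,u_\g Tu_\g^* .
\]
The map $E_2$ is unital and completely positive. The approximate equivariance of the $m_k$ shows that $E_2(T)$ commutes with every $u_\g$.

The algebra $D$ commutes with $B_0$, and $\G$ normalizes $B_0$. So $E_1$ and $E_2$ preserve commutation with $B_0$. They are also bimodular for the right action of $P$. Thus
\[
\Psi(T)=V_1^*\,E_2\big(E_1(\iota^*(T\otimes1)\iota)\big)\,V_1
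\]
has the required properties.
\end{proof}

\section{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $A\npreceq_MB$. Since $A$ is amenable relative to $B$, there is a central state. If it is not conical, then (3) holds by Proposition \ref{elliptic}.

If it is conical, apply Proposition \ref{average} with $B_0=B$. The range of $\Psi$ lies in $M'\cap\fB(L^2(M)z)=(zMz)^{\op}$. Composing $\Psi$ with the normalized trace gives a state on
\[
B'\cap\fB(L^2(M)p)=(p\langle M,e_B\rangle p)^{\op}.
\]
This state is central for $P^{\op}$, and it sends $a^{\op}$ to $\tau(az)/\tau(z)$ for $a\in P$. So (2) holds.
\end{proof}

\begin{lem}\label{whole}
Suppose that $\G$ has unbounded orbits in $X$, and let $z\in\mathcal Z(M)$ be a non-zero projection. Then $Mz$ is not elliptic.
\end{lem}

\begin{proof}
A right $Mz$-submodule of $L^2(M)z$ has the form $qL^2(M)$ for a projection $q\in M$. If it witnesses ellipticity, then $u_\g qu_\g^*\perp q$ for $|\g|\geq R$. Choose an infinite sequence $(\g_i)$ with $|\g_i^{-1}\g_k|\geq R$ for $i\neq k$. The projections $u_{\g_i}qu_{\g_i}^*$ are pairwise orthogonal and have the same trace. Hence $q=0$.
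\end{proof}

\begin{proof}[Proof of Corollary \ref{cartan}]
Write $\G=\G_1\times\dots\times\G_n$ and $M=B_i\rtimes\G_i$, where $B_i=B\rtimes\hat\G_i$. Let $z\in\mathcal Z(M)$ be a non-zero projection. Then $Az$ is amenable relative to $B_i$, and its normalizer generates $Mz$. Apply Theorem \ref{main} to the action of $\G_i$ from Examples \ref{examples}.A.

Alternative (3) is excluded by Lemma \ref{whole}. A state $\varphi$ as in (2) would give an invariant mean $f\mapsto\varphi(zfz)$ on $\ell^\infty(\G_i)$, which is impossible. Hence $Az\preceq_MB_i$ for all $i$ and $z$. By Proposition \ref{known}(2), $A\preceq_MB$.

Taking $B=L^\infty(Y)$ and using Proposition \ref{known}(1) gives $\mathcal C$-rigidity. Taking $B=\mathbb C$ shows that $L\G$ has no diffuse regular amenable subalgebra, and in particular no Cartan subalgebra.
\end{proof}

\begin{proof}[Proof of Corollary \ref{superrigid}]
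By Corollary \ref{cartan}, after composing with an inner automorphism, the isomorphism carries $L^\infty(Y)$ onto $L^\infty(Y')$. So the actions are orbit equivalent \cite{Si}. For these groups $\G$, any free ergodic p.m.p.\ action orbit equivalent to $\G\ca Y$ is virtually conjugate to it. This is proved in \cite{Ki} for mapping class groups and in \cite{GH} for $\mathrm{Out}(\mathbb F_N)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{prime}]
In both cases $M=B\rtimes\G$ is a non-amenable $\rm II_1$ factor and $B$ is abelian. Suppose that $M=P_1\bar\otimes P_2$ with $P_1,P_2$ of type $\rm II_1$. We may assume that $P_2$ is non-amenable.

Let $A\subseteq P_1$ be a hyperfinite $\rm II_1$ subfactor. Then $A\npreceq_MB$, and $P=\cN_M(A)''$ contains $P_2$. Since $P_2$ is a non-amenable factor, $P$ has no non-zero amenable direct summand. Apply Theorem \ref{main} to the action from Examples \ref{examples}.A. By Remark \ref{summand}, $P$ is elliptic, and hence so is $P_2$.

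Now $P_2\npreceq_MB$ and $\cN_M(P_2)''=M$. By Proposition \ref{elliptic}(2), $M$ is elliptic. This contradicts Lemma \ref{whole}.
\end{proof}

For relatively hyperbolic groups we use the Bowditch compactification in place of Proposition \ref{elliptic}.

\begin{lem}\label{parabolic}
Let $\G$, $\mathcal G\neq\emptyset$ and $X$ be as in Examples \ref{examples}.B. If $A\npreceq_MB\rtimes\Sigma$ for all $\Sigma\in\mathcal G$, then every central state is conical.
\end{lem}

\begin{proof}
The orbit map extends to a continuous equivariant map $\pi:\beta\G\to\Delta X$. For a vertex $v$, let $e_v$ be the spectral projection of $\pi^{-1}(v)$ in the GNS representation of a central state. There are only countably many vertices. So if the state is not conical, then $e_v\xi\neq0$ for some $v$.

Let $\Sigma$ be the stabilizer of $v$. The non-zero positive operator $K=V^*e_vV$ commutes with the left action of $B\rtimes\Sigma$ and with the right action of $A$. Thus $JKJ\in A'\cap p\langle M,e_{B\rtimes\Sigma}\rangle p$. Up to normalization, its trace is
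\[
\sum_{\g\in\G/\Sigma}\ip{Ku_\g^*}{u_\g^*}=\sum_{\g\in\G/\Sigma}\|e_{\g v}\xi\|^2\leq1 .
\]
By Theorem \ref{popa}, $A\preceq_MB\rtimes\Sigma$. Since $\Sigma$ is contained in a conjugate of a member of $\mathcal G$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relhyp}]
Assume that the first alternative fails. Put $B_i=B\rtimes\hat\G_i$ and $C_i=B\rtimes(\G_1\times\dots\times\G_i)$, so that $C_0=B$ and $C_n=M$. Starting from $z_0=p$, we construct decreasing non-zero projections $z_i\in P'\cap pMp$ and unital completely positive maps
\[
\Psi_i:C_{i-1}'\cap\fB(L^2(M)z_{i-1})\to C_i'\cap\fB(L^2(M)z_i)
\]
that are bimodular for the right actions of $P$.

Given $z_{i-1}$, view $M$ as $B_i\rtimes\G_i$. The algebra $Az_{i-1}$ is amenable relative to $B_i$, and it intertwines into no $B_i\rtimes\Sigma$ with $\Sigma\in\mathcal G_i$. By Lemma \ref{parabolic} it has a conical central state. Its normalizing algebra contains $Pz_{i-1}$. Proposition \ref{average}, applied with the $\G_i$-invariant subalgebra $C_{i-1}\subseteq B_i$, now provides $z_i$ and $\Psi_i$.

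Composing $\Psi_n\circ\dots\circ\Psi_1$ with the normalized trace on $(z_nMz_n)^{\op}$ gives condition (2), as in the proof of Theorem \ref{main}.

Finally, suppose that $B$ is amenable and $P$ is not. Choose a non-zero $z\in\mathcal Z(P)$ such that $Pz$ has no amenable direct summand. Apply what we have proved to $Az$. By Remark \ref{summand}, the algebra $\cN_{zMz}(Az)''\supseteq Pz$ has a non-zero amenable direct summand. Then so does $Pz$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{solid}]
Let $A\subseteq M=L\G$ be diffuse and amenable, and suppose that $P=\cN_M(A)''$ is not amenable. Choose a non-zero $z\in\mathcal Z(P)$ such that $Pz$ has no amenable direct summand. By Theorem \ref{relhyp}, $Az\preceq_ML\Sigma$ for some peripheral subgroup $\Sigma$. Peripheral subgroups are almost malnormal, so Proposition \ref{known}(3) gives $Pz\preceq_ML\Sigma$. This is impossible, since $L\Sigma$ is amenable.
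\end{proof}

\end{document}
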